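\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gt}{\widetilde{\mathcal{G}}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Hom}{\operatorname{Hom}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[Hofer's distance on Legendrians]{Unboundedness of the Legendrian Hofer distance and of the contactomorphism group in real projective space}
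\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 8$. We prove that the Legendrian isotopy class of $\RP^n$ in the standard contact $\RP^{2n+1}$ has infinite Hofer diameter. We also show that the identity component of the contactomorphism group of $\RP^{2n+1}$ carries a non-trivial homogeneous quasimorphism, and so is not uniformly perfect.
\end{abstract}

\maketitle

\section{Introduction}

Let $V=\R^{n+1}\times\R^{n+1}$, with coordinates $z=(q,p)$. We view $\RP^{2n+1}$ as the quotient of the unit sphere of $V$ by $\pm1$, with the contact form $\alpha=\frac12(p\cdot dq-q\cdot dp)$, and we write $\Cont$ for the identity component of its group of contactomorphisms. A function $H\in C^\infty([0,1]\times\RP^{2n+1})$ generates a contact isotopy $\phi^t_H$, whose vector field $X_t$ satisfies $\alpha(X_t)=H_t$. Shelukhin's contact Hofer norm \cite{She} is
$$\Vert\phi\Vert=\inf\Big\{\int_0^1\max|H_t|\,dt\;:\;\phi^1_H=\phi\Big\}.$$

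Let $\Lambda_0\cong\RP^n$ be the Legendrian $\{p=0\}$ and put $\LL=\{\phi(\Lambda_0):\phi\in\Cont\}$. The Legendrian Hofer distance \cite{RZ} on $\LL$ is
$$d(\Lambda_1,\Lambda_2)=\inf\{\Vert\phi\Vert:\phi\in\Cont,\ \phi(\Lambda_1)=\Lambda_2\}.$$

The analogous spaces of Lagrangians are known to be unbounded for diameters of the disc \cite{Kh}, for the standard Lagrangian in the ball \cite{Sey}, for Clifford tori \cite{Zap} and, very recently, for equators of the two-sphere \cite{PS}. In contact topology the question is tied to an algebraic one, of the kind raised by Burago, Ivanov and Polterovich \cite{BIP}. The identity component of the contactomorphism group of a closed contact manifold is perfect \cite{Ryb}. Is it uniformly perfect, that is, is every element a product of a bounded number of commutators? The answer is yes for the standard contact sphere \cite{FPR}, as it is for the identity component of the diffeomorphism group of any closed manifold of odd dimension \cite{BIP,Tsu}.

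The usual obstruction to uniform perfectness is a quasimorphism. Givental's non-linear Maslov index \cite{Giv,BS} is one on the \emph{universal cover} of $\Cont$, and it has been extended to the universal covers for other prequantization spaces \cite{BZ,GKPS}. It gives the unboundedness of several metrics on these covers \cite{CS,FPR}. However, it is non-zero on the loop formed by the Reeb flow, so it descends neither to $\Cont$ nor to $\LL$. To the best of my knowledge it has been open whether $\Cont$ and $\LL$ are unbounded. Nor do I know an earlier example of a closed contact manifold for which the identity component of the contactomorphism group has a non-trivial homogeneous quasimorphism. We prove the following.

\begin{theo}\label{main}
Let $n\geq8$. There exist $g\in\Cont$ and constants $C,D>0$ such that:
\begin{enumerate}[(a)]
\item For all $k,l\in\Z$,
$$\frac{|k-l|-D}{C}\leq d\big(g^k(\Lambda_0),g^l(\Lambda_0)\big)\leq C\,|k-l|.$$
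\item If $g^k$ is a product of $r$ factors, each of which is a commutator in $\Cont$ or an element of $\Cont$ preserving some member of $\LL$, then $r\geq|k|/C$.
\end{enumerate}
In particular, $(\LL,d)$ is unbounded, $\Cont$ is not uniformly perfect, and the Hofer norm and the fragmentation norm with respect to a small ball are unbounded on $\Cont$.
\end{theo}

\begin{remark*}
The bound $n\geq8$ is used only in the example at the very end of the paper. I do not know whether the theorem holds for $1\leq n\leq7$.
\end{remark*}

\section{Proof of Theorem \ref{main}}

A function $\mu$ on a group is a quasimorphism if $|\mu(ab)-\mu(a)-\mu(b)|$ is bounded; the least bound is its defect. It is homogeneous if $\mu(a^k)=k\mu(a)$ for all $k\in\Z$. Every quasimorphism lies at bounded distance from its homogenization $\lim_k\mu(a^k)/k$. A homogeneous quasimorphism is invariant under conjugation, additive on commuting elements, and bounded by its defect on commutators; see \cite{Cal}.

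In Section \ref{construction} we construct a homogeneous quasimorphism $\eta:\Cont\to\R$ for every $n\geq1$.

\begin{theo}\label{quasi}
The quasimorphism $\eta$ has the following properties.
\begin{enumerate}
\item\label{lip} There is a constant $C_0>0$ such that $|\eta(\phi)|\leq C_0\Vert\phi\Vert$ for all $\phi\in\Cont$.
\item\label{stab} If $\phi(\Lambda_0)=\Lambda_0$, then $\eta(\phi)=0$.
\item\label{nonzero} If $n\geq8$, then $\eta(g)\geq\frac12$ for some $g\in\Cont$.
\end{enumerate}
\end{theo}

The plan of bounding a Hofer distance from below by a Lipschitz quasimorphism which vanishes on a stabilizer is that of Khanevsky \cite{Kh} and Seyfaddini \cite{Sey}. Seyfaddini proves the vanishing by following the rescalings $s^2F(\cdot/s)$ of a Hamiltonian $F$ towards $s=0$, and then removing a bounded error by homogeneity. We apply the same rescaling to generating functions (Lemma \ref{rescale}). Here it does double duty: a loop of contactomorphisms ends in the stabilizer of $\Lambda_0$, so the argument also shows that $\eta$ descends from the universal cover.

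We obtain $\eta$ as the difference between Givental's index and a version of it in which $K$-theory replaces mod $2$ cohomology. Differences of quasimorphisms built with two kinds of coefficients were used for Hamiltonian diffeomorphisms of $\C P^n$ by Kawamoto and Shelukhin \cite{KS}; see also \cite{Zap}.

\begin{proof}[Proof of Theorem \ref{main}]
Take $g$ from Property \eqref{nonzero}, and let $D_0$ be the defect of $\eta$. The map $g^{k-l}$ sends $g^l(\Lambda_0)$ to $g^k(\Lambda_0)$ and has norm at most $|k-l|\,\Vert g\Vert$. This gives the upper bound in (a).

Let $\phi$ be any element of $\Cont$ sending $g^l(\Lambda_0)$ to $g^k(\Lambda_0)$. Then $g^{-k}\phi g^l$ preserves $\Lambda_0$. It is conjugate to $\phi g^{l-k}$, so $\eta(\phi g^{l-k})=0$ by Property \eqref{stab}. Using Property \eqref{lip} we get
$$C_0\Vert\phi\Vert\geq|\eta(\phi)|\geq\tfrac12|k-l|-D_0,$$
which is the lower bound in (a).

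An element preserving a member of $\LL$ is conjugate to one preserving $\Lambda_0$. Hence $|\eta|\leq D_0$ on each factor in (b), and $\frac12|k|\leq|\eta(g^k)|\leq2rD_0$. Finally, a contactomorphism supported in a ball disjoint from $\Lambda_0$ preserves $\Lambda_0$, so (b) implies the claim about fragmentation.
\end{proof}

\section{Construction of the Quasimorphism}\label{construction}

We follow the generating function method of Givental \cite{Giv}, see also \cite{Cha,The,GKPS}. Since we run it with two different indices, we include the proofs.

\subsection{Two indices of symmetric sets}\label{indices}

Let $A$ be a compact subset of a Euclidean sphere with $A=-A$. Let $\bar A=A/\pm1$, and let $\ell$ be the real line bundle on $\bar A$ associated to this double cover. Put
$$u=w_1(\ell)\in\check H^1(\bar A;\F_2),\qquad\xi=1-\ell\otimes\C\in K^0(\bar A),$$
and define
$$\ind_H A=\min\{j\geq0:u^j=0\},\qquad\ind_K A=2\min\{j\geq0:\xi^j=0\}.$$
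The index of a symmetric open subset of a sphere is the largest index of its compact symmetric subsets. The first index is the one used by Givental. Indices of the second kind are classical in Borsuk--Ulam theory \cite{Bar,PfSt}, and a close relative appears in gauge theory \cite{Man}. From now on $\ind$ stands for either of the two.

We need three facts about complex $K$-theory.
\begin{itemize}
\item If $\Z/m$ acts on $\C^k$ by scalars, then $K^0(S^{2k-1}/(\Z/m))=\Z[t]/(t^m-1,(1-t)^k)$, where $t$ is the line bundle of the standard character \cite[\S2.7]{Ati}. In particular $\xi^2=2\xi$, and the torsion subgroup of $K^0(\RP^{2k-1})$ is generated by $\xi$ and has order $2^{k-1}$.
\item The manifold $\RP^{2k-1}$ is stably complex, so it satisfies Poincar\'e--Lefschetz duality in $K$-theory.
\item For finite complexes $Y$, the universal coefficient theorem \cite{Yos} gives a natural isomorphism $\Tors K^0(Y)\cong\Hom(\Tors K_1(Y),\Q/\Z)$.
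\end{itemize}

\begin{lemma}\label{sets}
Let $A,B$ be symmetric subsets of spheres, both compact or both open.
\begin{enumerate}[(i)]
\item If there is an odd continuous map $A\to B$, then $\ind A\leq\ind B$.
\item If $A,B$ lie in the same sphere, then $\ind(A\cup B)\leq\ind A+\ind B$.
\item If $A$ is a compact $C^1$ manifold, possibly with boundary, and $H^j(A;\Z)=0$ for all $j\geq\lambda$, then $\ind A\leq\lambda+1$.
\item Let $N$ be even and $S^{N-1}=A\cup B$, where $A,B$ are compact smooth submanifolds of codimension zero and $A\cap B=\partial A=\partial B$. Then
$$N\leq\ind A+\ind B\leq N+2.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the naturality of $u$ and $\xi$. For compact sets, (ii) holds because the product of a class vanishing on $\bar A$ and a class vanishing on $\bar B$ vanishes on $\bar A\cup\bar B$. The open case follows by splitting a compact subset of $A\cup B$ into compact subsets of $A$ and of $B$.

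(iii) If $\lambda=0$ then $A$ is empty, so let $\lambda\geq1$. Denote by $\Z^+$ and $\Z^-$ the trivial and the twisted integer local systems on $\bar A$. The Gysin sequences
$$H^j(A;\Z)\to H^j(\bar A;\Z^\pm)\to H^{j+1}(\bar A;\Z^\mp)$$
show that the second arrow is injective for $j\geq\lambda$. As $\bar A$ has finite dimension, $H^j(\bar A;\Z)=0$ for $j\geq\lambda$. Thus $u^\lambda=0$. Moreover, by the Atiyah--Hirzebruch spectral sequence, a class in $K^0(\bar A)$ is zero if it vanishes on the $(\lambda-1)$-skeleton. Since $\xi$ vanishes on the $1$-skeleton, $\xi^j$ vanishes on the $(2j-1)$-skeleton. So $\xi^j=0$ when $2j\geq\lambda$.

(iv) Write $N=2k$ and $P=\RP^{N-1}$. Both indices of $S^{N-1}$ equal $N$, so the lower bound follows from (ii). For the upper bound we may assume that $A$ and $B$ are non-empty. In either theory, the Poincar\'e dual of a homology class of $P$ coming from $\bar A$ restricts to zero on $\bar B$.

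Let $a=\ind_HA$. Since $u^{a-1}\neq0$ on $\bar A$, the generator of $H_{a-1}(P;\F_2)$ comes from $\bar A$. Its dual $u^{N-a}$ vanishes on $\bar B$, so $\ind_HB\leq N-a$.

Now let $2^a$ and $2^b$ be the orders of $\xi$ on $\bar A$ and on $\bar B$. Since $\xi^j=2^{j-1}\xi$ for $j\geq1$, we have $\ind_KA=2a+2$ and $\ind_KB=2b+2$. By universal coefficients, there is a torsion class in $K_1(\bar A)$ whose pairing with $\xi$ has order $2^a$ in $\Q/\Z$. By naturality, its image in $K_1(P)$ is a torsion class of order at least $2^a$. The dual of this image is a multiple of $\xi$, of order at least $2^a$, which vanishes on $\bar B$. Hence $2^b\leq2^{k-1-a}$, and $\ind_KA+\ind_KB\leq N+2$.
\end{proof}

\subsection{The index of a conical function}

We call a continuous function $F:\R^N\to\R$ \emph{conical} if $F(tz)=t^2F(z)$ for all $t\in\R$, and we set
$$\iota(F)=\ind\big(\{F<0\}\cap S^{N-1}\big).$$
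This number is invariant under linear changes of variables, and $F\leq F'$ implies $\iota(F)\geq\iota(F')$. We say that $F$ is \emph{regular} if it is $C^1$ and has no critical point other than $0$. By Euler's identity, this means that $0$ is a regular value of $F|_{S^{N-1}}$. We write $(F\oplus F')(z,z')=F(z)+F'(z')$.

\begin{lemma}\label{functions}
Let $F,F'$ be conical.
\begin{enumerate}[(a)]
\item $\iota(F\oplus F')\leq\iota(F)+\iota(F')$.
\item If $E\subset\R^N$ is a subspace of codimension $c$, then $\iota(F|_E)\leq\iota(F)\leq\iota(F|_E)+c+1$.
\item If $F$ is regular, then $\iota(F)=\ind(\{F\leq0\}\cap S^{N-1})$, and $\iota$ is constant on the conical functions uniformly close to $F$ on the sphere. Hence $\iota$ is constant along paths of regular functions.
\item If $F$ is regular and $N$ is even, then $N\leq\iota(F)+\iota(-F)\leq N+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the set $\{F\oplus F'<0\}$ is covered by the open sets where $F(z)<0$ and where $F'(z')<0$. They map to $\{F<0\}$ and $\{F'<0\}$ by projection.

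The first inequality in (b) is clear. For the second, let $\pi$ be the orthogonal projection to $E$. The set $\{F<0\}$ is covered by $\{F\circ\pi<0\}$, which maps to $\{F|_E<0\}$, and by $\R^N\setminus E$, which maps to $S^{c-1}$. Now use Lemma \ref{sets}(i)--(iii).

For (c), take a smooth vector field $X$ on the sphere, invariant under $-1$, with $dF(X)<0$ along $\{F=0\}$. Its time-$1$ map sends $\{F\leq0\}$ into $\{F<0\}$, and hence sends $\{F\leq\delta\}$ into $\{F<-\delta\}$ for some $\delta>0$. If $F_1$ and $F_2$ are both $\delta$-close to $F$ on the sphere, it therefore sends $\{F_1<0\}$ into $\{F_2<0\}$. Both claims follow from Lemma \ref{sets}(i).

In (d) we may assume, by (c), that $F$ is smooth on the sphere. Then Lemma \ref{sets}(iv) applies.
\end{proof}

The next lemma is our version of the rescaling argument of \cite{Sey}. Its point is that the conclusion does not depend on which index is used.

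\begin{lemma}\label{rescale}
Let $N$ be even and let $F:\R^N\to\R$ be a regular conical function with Lipschitz gradient. Suppose that, for some linear function $\beta$, the function $f=F-\beta$ has exactly one critical point, that $f$ is smooth near it, and that it is non-degenerate of Morse index $\lambda$. Then $|\iota(F)-\lambda|\leq1$.
\end{lemma}

\begin{proof}
Consider the rescalings
$$f_s(z)=s^2f(z/s)=F(z)-s\beta(z),\qquad0<s\leq1,$$
which extend to $s=0$ by $f_0=F$. As $F$ is regular, there are $c,R>0$ such that $|\nabla f_s(z)|\geq c|z|$ for all $|z|\geq R$ and $s\in[0,1]$. Choose $b$ larger than all the values $|f_s(z)|$ with $|z|\leq2R$. The vector field $Y_s=\beta\,\nabla f_s/|\nabla f_s|^2$ is bounded and locally Lipschitz on $\{|z|\geq R\}$, and it satisfies $\partial_sf_s+df_s(Y_s)=0$. After we cut it off inside $\{|z|\leq2R\}$, its flow carries $\{F\leq-b\}$ homeomorphically onto $\{f\leq-b\}$.

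The function $f$ satisfies the Palais--Smale condition and its only critical value lies in $(-b,b)$. By Morse theory, $H^*(\R^N,\{f\leq-b\};\Z)$ is $\Z$ in degree $\lambda$ and zero otherwise. On the other hand, $\{F\leq-b\}$ is homotopy equivalent to the compact manifold $A=\{F\leq0\}\cap S^{N-1}$. So $H^j(A;\Z)=0$ for $j\geq\lambda$, and Lemmas \ref{sets}(iii) and \ref{functions}(c) give $\iota(F)\leq\lambda+1$.

The same argument for $-F$ gives $\iota(-F)\leq N-\lambda+1$. By Lemma \ref{functions}(d), $\iota(F)\geq\lambda-1$.
\end{proof}

Taking $\beta=0$, we see that a non-degenerate quadratic form $B$ of index $\lambda$ on an even-dimensional space satisfies
\begin{equation}\label{quadratic}
|\iota(B)-\lambda|\leq1.
\end{equation}

\subsection{Constructing $\eta$}\label{constructing}

Let $\G$ be the identity component of the group of symplectomorphisms of $V\setminus\{0\}$ which commute with all non-zero real scalars. We extend them by $0\mapsto0$. A contact Hamiltonian $H_t$ extends to a conical function on $V$, and the flow of $\dot q=\partial_pH_t$, $\dot p=-\partial_qH_t$ is a path in $\G$ lifting $\phi^t_H$. The map $\G\to\Cont$ is a double cover, and we denote by $\Gt$ the common universal cover.

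A \emph{letter} is a conical function $h(Q,p)$ on $V$, smooth away from $0$, such that $\sup\Vert\partial_Q\partial_ph\Vert<1$. Letters have Lipschitz gradient and form a convex set. By the contraction principle, both maps
$$(Q,p)\mapsto(Q-\partial_ph,\;p),\qquad(Q,p)\mapsto(Q,\;p-\partial_Qh)$$
are homeomorphisms of $V$, and they restrict to diffeomorphisms of $V\setminus\{0\}$. So the equations
\begin{equation}\label{letter}
q=Q-\partial_ph(Q,p),\qquad P=p-\partial_Qh(Q,p)
\end{equation}
define a map $\Phi_h(q,p)=(Q,P)$. It is symplectic because $P\cdot dQ+q\cdot dp=d(Q\cdot p-h)$. The path $\Phi_{th}$, $t\in[0,1]$, defines an element $[h]\in\Gt$. Conversely, if $\Phi\in\G$ is $C^1$-close to the identity on the sphere, then $(Q,p)$ are coordinates on its graph. The conical primitive of $(Q-q)\cdot dp-(P-p)\cdot dQ$ is then a letter $h$ with $\Phi_h=\Phi$, and it depends continuously on $\Phi$.

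A \emph{word} is a sequence of letters $\sigma=(h_1,\dots,h_m)$. We put $[\sigma]=[h_m]\cdots[h_1]$ and $\Phi_\sigma=\Phi_{h_m}\cdots\Phi_{h_1}$. If $\gamma$ is a path in $\G$ starting at the identity and $r$ is large, the maps $\gamma(\frac jr)\gamma(\frac{j-1}r)^{-1}$, $1\leq j\leq r$, give a word $w_r(\gamma)$. By convexity it represents the class of $\gamma$. So every element of $\Gt$ is represented by a word.

To a word we attach the conical function on $V^m$
$$F_\sigma(q_1,p_1,\dots,q_m,p_m)=\sum_{j=1}^m\big(p_j\cdot(q_j-q_{j-1})-h_j(q_j,p_j)\big),\qquad q_0=0.$$
For $x\in\R^{n+1}$, replacing $q_0=0$ by $q_0=x$ turns $F_\sigma$ into $F_\sigma-p_1\cdot x$. By \eqref{letter}, the critical points of this function are the solutions of
\begin{equation}\label{critical}
\Phi_{h_j}(q_{j-1},p_j)=(q_j,p_{j+1})\quad(1\leq j\leq m),\qquad q_0=x,\quad p_{m+1}=0.
\end{equation}
In particular, $F_\sigma$ is regular if and only if $\Phi_\sigma(\{q=0\})\cap\{p=0\}=\{0\}$. In that case we call $\sigma$ regular. Define
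$$\nu^\pm(\sigma)=\iota(\pm F_\sigma)-m(n+1),\qquad\nu=\nu^+.$$
We write $\approx$ and $\lesssim$ for equalities and inequalities which hold up to an additive constant depending only on $n$.

\begin{lemma}\label{words}
For all words $\sigma,\sigma'$ we have:
\begin{enumerate}[(a)]
\item $\nu^+(\sigma)+\nu^-(\sigma)\approx0$.
\item $\nu(\sigma\sigma')\approx\nu(\sigma)+\nu(\sigma')$, where $\sigma\sigma'$ is the concatenation.
\item If $[\sigma]=[\sigma']$, then $\nu(\sigma)\approx\nu(\sigma')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be a letter. The restriction of $F_{\sigma k}$ to $\{q_{m+1}=p_{m+1}=0\}$ is $F_\sigma$, so Lemma \ref{functions}(b) gives
\begin{equation}\label{append}
\nu^\pm(\sigma k)\approx\nu^\pm(\sigma).
\end{equation}
The group $U(n+1)$ acts transitively on $\RP^{2n+1}$. Hence almost every unitary map moves a given $n$-dimensional submanifold off $\Lambda_0$. Taking such a map near the identity, we find a letter $k$, depending only on $\Phi_\sigma$, for which $\sigma k$ is regular. Now (a) follows from \eqref{append} and Lemma \ref{functions}(d).

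Let $m$ be the length of $\sigma$. On the subspace $\{q_m=0\}$, the function $F_{\sigma\sigma'}$ equals $(F_\sigma|_{q_m=0})\oplus F_{\sigma'}$. By Lemma \ref{functions}(a) and (b),
$$\nu^\pm(\sigma\sigma')\lesssim\nu^\pm(\sigma)+\nu^\pm(\sigma').$$
Together with (a), these two inequalities prove (b).

We turn to (c). Suppose that the $j$-th letter of a word is zero, and replace the variables $q_j,p_j$ by $v=q_j-q_{j-1}$ and $v'=p_j-p_{j+1}$, with $p_{j+1}=0$ if the letter is the last one. The function of the word then becomes $v\cdot v'$ plus the function of the word with this letter deleted. Thus, if $\hat\sigma$ is obtained by inserting $r$ zero letters in $\sigma$, then $F_{\hat\sigma}$ is linearly equivalent to $F_\sigma\oplus B$, where $B$ is a non-degenerate quadratic form of signature $(r(n+1),r(n+1))$. By Lemma \ref{functions}(a) and \eqref{quadratic}, $\nu^\pm(\hat\sigma)\leq\nu^\pm(\sigma)+1$. So (a) gives $\nu(\hat\sigma)\approx\nu(\sigma)$, with a constant independent of $r$.

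We claim that, after inserting zeros, $\sigma$ and $\sigma'$ can be joined by a path of words $\sigma_s$ along which $\Phi_{\sigma_s}$ is constant. We may assume that both have length $m$. For a letter $h$ let $\gamma_s(t)=\Phi_{(s+t(1-s))h}\Phi_{sh}^{-1}$. If $r$ is large, the words $(sh,w_r(\gamma_s))$ join $(0,w_r(\gamma_0))$ to $(h,0,\dots,0)$, and their product is always $\Phi_h$. Doing this for each letter, we join $\sigma$, with zeros inserted, to the word $w_{mr}(\Gamma)$ with a zero in front of each block of $r$ letters. Here $\Gamma$ is the concatenation of the paths defined by the letters of $\sigma$. We do the same for $\sigma'$ and get a path $\Gamma'$. As $[\sigma]=[\sigma']$, there is a homotopy $\Gamma_s$ from $\Gamma$ to $\Gamma'$ with fixed ends. For large $r$ the words $w_{mr}(\Gamma_s)$, with the same zeros inserted, complete the required path.

A single letter $k$ makes all the words $\sigma_sk$ regular. By Lemma \ref{functions}(c), $\nu(\sigma_sk)$ is constant in $s$, and (c) follows from \eqref{append}.
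\end{proof}

By Lemma \ref{words}, choosing a word for each element of $\Gt$ turns $\nu$ into a quasimorphism. Its homogenization does not depend on the choices:
$$\mu([\sigma])=\lim_{k\to\infty}\frac{\nu(\sigma^k)}{k}.$$
The two indices give two homogeneous quasimorphisms $\mu_H,\mu_K:\Gt\to\R$. The first is a form of Givental's asymptotic index, although we do not need this fact. We define
$$\eta=\mu_K-\mu_H.$$

\subsection{Proof of Theorem \ref{quasi}}

We begin with Property \eqref{stab}, which will also show that $\eta$ is defined on $\Cont$. Let $\sigma$ be a word such that $\Phi_\sigma$ preserves $L=\{p=0\}$. Then $\sigma$ is regular. Fix $x\neq0$. By \eqref{critical}, the critical points of $f=F_\sigma-p_1\cdot x$ correspond to the points $(x,p_1)$ which $\Phi_\sigma$ sends into $L$. There is exactly one, namely $(x,0)$. Its orbit avoids the origin, so all the pairs $(q_j,p_j)$ are non-zero and $f$ is smooth near the critical point. The kernel of the Hessian consists of the solutions of the linearization of \eqref{critical}, that is, of the vectors $(0,\delta p_1)$ which $d\Phi_\sigma$ sends into $L$. Since $d\Phi_\sigma(L)=L$ at $(x,0)$, this kernel is zero.

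By Lemma \ref{rescale}, both indices of $F_\sigma$ are within $1$ of the Morse index of this critical point. Hence $|\nu_K(\sigma)-\nu_H(\sigma)|\leq2$. The same holds for every power $\sigma^k$, and so $\eta([\sigma])=0$.

Thus $\eta$ vanishes on every element of $\Gt$ whose image in $\Cont$ preserves $\Lambda_0$. This includes the kernel of $\Gt\to\Cont$, which is central. Therefore $\eta$ descends to a homogeneous quasimorphism on $\Cont$, and Property \eqref{stab} holds.

\medskip
To prove Property \eqref{lip}, let $\mu$ be $\mu_H$ or $\mu_K$. Suppose first that a path $\gamma$ is generated by $H\geq0$. The letter $h_t$ of the flow over a short interval $[t_0,t]$ satisfies the Hamilton--Jacobi equation $\partial_th_t(Q,p)=H_t(Q,P)$, with $h_{t_0}=0$. So for large $r$ the letters of $\sigma=w_r(\gamma)$ are non-negative. Then $F_{\sigma^k}$ is bounded above by the quadratic form of the zero word of the same length, and \eqref{quadratic} gives $\nu(\sigma^k)\geq-1$. Hence $\mu([\gamma])\geq0$. In the same way, $H\leq0$ implies $\mu([\gamma])\leq0$.

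Let $\rho_t\in\Gt$ be the Reeb flow, which is the unitary flow generated by $|z|^2$. For small $|t|$ it is represented by a single letter, so $\mu(\rho_t)$ is bounded for such $t$. By homogeneity, $|\mu(\rho_t)|\leq C_1(|t|+1)$ for all $t$, for some constant $C_1$.

Now let $\tilde\phi\in\Gt$ be generated by an arbitrary $H$. Choose a smooth function $a(t)\geq\max|H_t|$ and put $T=\int_0^1a\,dt$. Then $\rho_T\tilde\phi$ is generated by a non-negative Hamiltonian and $\rho_{-T}\tilde\phi$ by a non-positive one. It follows that $|\mu(\tilde\phi)|\leq C_1(T+1)+\mathrm{Def}(\mu)$. Applying this to the powers of $\tilde\phi$ gives $|\mu(\tilde\phi)|\leq C_1T$. Property \eqref{lip} follows, with $C_0$ the sum of the constants $C_1$ for the two indices.

\medskip
For Property \eqref{nonzero} we first find a conical function whose repeated direct sums distinguish the two indices. The lower bound below adapts the estimate of Pfister and Stolz \cite{PfSt} for the level of a projective space.

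\begin{lemma}\label{example}
If $n\geq8$, there is a regular conical function $U$ on $\R^{n+1}$, smooth away from $0$, such that for all $m\geq1$
$$\iota_H(U^{\oplus2m})\leq4m,\qquad\iota_K(U^{\oplus2m})\geq5m.$$
\end{lemma}

\begin{proof}
Identify $\C^3$ with the polynomials $y=y_0+y_1X+y_2X^2$, and let $Y\subset\C^3$ be the cone where $y_2\in\R\cup i\R$. It is invariant under multiplication by $i$. For $y\in Y$ the coefficient of $X^4$ in $y^2$ is real, so $y^2$ lies in $\C^4\times\R=\R^9\subset\R^{n+1}$. Let
$$Z=\{y^2/|y^2|:y\in Y\cap S^5\}\subset S^n.$$
We have $(iy)^2=-y^2$, and $y^2$ determines $y$ up to sign. So $Z$ is compact and symmetric, and $Y\cap S^5\to\bar Z$ is a principal $\Z/4$-bundle which induces the double cover $Z\to\bar Z$. The generator of $H^1(\Z/4;\F_2)$ has square zero, and hence $u^2=0$ on $\bar Z$. By continuity of \v Cech cohomology, some compact symmetric neighbourhood of $Z$ has $\ind_H\leq2$. Choose a smooth even function on $S^n$ which is negative on $Z$, is positive outside this neighbourhood, and has $0$ as a regular value. Let $U$ be its conical extension. Then $\iota_H(U)\leq2$, and the first inequality follows from Lemma \ref{functions}(a).

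The segments from $(1,0)$ to $(0,1)$ and from $(0,1)$ to $(i,0)$ lie in $(\R\cup i\R)^2\setminus\{0\}$. Parametrize their union by the first quarter of the unit circle, and extend by multiplication by $i$ and by positive scalars. This gives a continuous map $(a,b):\C\to(\R\cup i\R)^2$ which commutes with $i$ and vanishes only at $0$. The map
$$\C^5\to Y\times Y,\qquad(y_0,y_1,y_0',y_1',w)\mapsto\big((y_0,y_1,a(w)),\,(y_0',y_1',b(w))\big)$$
has the same two properties. Take $m$ copies of it, square each of the $2m$ polynomials, and normalize. We get a continuous map
$$e:S^{10m-1}\to\{U^{\oplus2m}<0\}\cap S^{2m(n+1)-1},\qquad e(iy)=-e(y).$$
Suppose that $\xi^j=0$ on the quotient of the image of $e$. The pull-back of $\ell\otimes\C$ to $S^{10m-1}/(\Z/4)$ is $t^2$, so $(1-t^2)^j=0$ in $\Z[t]/(t^4-1,(1-t)^{5m})$. Setting $t=i$, we find that $(1-i)^{5m}$ divides $2^j$ in $\Z[i]$. Since $2=i(1-i)^2$, this means $2j\geq5m$.
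\end{proof}

It remains to produce a contactomorphism whose iterates have these direct sums as generating functions, up to a deformation. We use a homogeneous standard map near its anti-integrable limit, in the sense of \cite{AA}.

Let $W_0(Q,p)=U(Q)+\frac12|p|^2$. It is regular, so $|\nabla W_0(z)|\geq c|z|$ for some $c>0$. It need not be smooth along $\{Q=0\}$, and we correct this as follows. Let $\chi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$, and put
$$E(Q,y)=\chi(|Q|/|y|)\,U(Q),\qquad W_\delta(Q,p)=W_0(Q,p)-E(Q,\delta p),\qquad0<\delta\leq1.$$
The function $W_\delta$ is conical and smooth away from $0$. The function $E$ is conical, $C^1$ and supported in $\{|Q|\leq2|y|\}$, so $|\nabla E|\leq C_2|y|$ for some $C_2$. Also $\Vert\partial_Q\partial_yE\Vert\leq C_2$ after enlarging $C_2$, because $\partial_yE$ is supported in $\{|y|\leq|Q|\leq2|y|\}$. Consequently
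$$|\nabla(W_\delta-W_0)(z)|\leq C_2\delta|z|,\qquad\Vert\partial_Q\partial_pW_\delta\Vert\leq C_2\delta.$$
Put $R=4/c$ and fix $\delta$ with $RC_2\delta<1$. Then $h=-RW_\delta$ is a letter. Let $g\in\Cont$ be the image of $[h]$.

For the word $\sigma=(h,\dots,h)$ of length $2m$ we have
$$F_\sigma=R\,W_0^{\oplus2m}+R\,(W_\delta-W_0)^{\oplus2m}+\sum_jp_j\cdot(q_j-q_{j-1}).$$
At a point $z\in V^{2m}$, the gradient of the first term has norm at least $4|z|$. The gradients of the second and third terms have norm at most $|z|$ and $2|z|$. So the segment from $F_\sigma$ to $R\,W_0^{\oplus2m}$ consists of regular functions. By Lemma \ref{functions}, for either index,
$$\iota(F_\sigma)=\iota(W_0^{\oplus2m})=\iota(U^{\oplus2m}).$$
The second equality holds because $W_0^{\oplus2m}$ is the direct sum of $U^{\oplus2m}$ and a positive definite form. Lemma \ref{example} now gives $\nu_K(\sigma)-\nu_H(\sigma)\geq m$. Dividing by $2m$ and letting $m\to\infty$, we obtain $\eta(g)\geq\frac12$. This proves Property \eqref{nonzero}, and with it Theorem \ref{quasi}. \qed

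\end{document}
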